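\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\f}{\mathfrak f}
\newcommand{\ve}{\varepsilon}
\newcommand{\bchi}{\overline{\chi}}
\DeclareMathOperator{\tr}{tr}
\def\sumstar{\mathop{{\sum}^{\star}}}
\def\sumflat{\mathop{{\sum}^{\flat}}}

\begin{document}

\title{The optimal cubic large sieve in the conductor aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the bound $A+B+(AB)^{2/3}$ of Heath-Brown's cubic large sieve holds for the family of all cubic Hecke characters of conductor norm at most $A$, over any number field containing the cube roots of unity. It is optimal over $\Q(\zeta_3)$, and for $B>A^{1/2}$ it is stronger than what the Lindel\"of hypothesis gives term by term. We also obtain the corresponding optimal bound for sequences with arbitrary support, improve the large sieve for cubic Dirichlet characters, and bound the second moment of $n$-th order Hecke $L$-functions ordered by conductor by $X^{13/12+\ve}$, for every $n$.
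\end{abstract}

\maketitle

\section{Introduction}

Heath-Brown's cubic large sieve \cite{HB00} is the inequality
\begin{equation}\label{eq:HB}
\sum_{|a|\le A}\mu^2(a)\Big|\sum_{|b|\le B}\mu^2(b)\lambda_b\Big(\frac ab\Big)_3\Big|^2\ll_\ve (AB)^\ve\big(A+B+(AB)^{2/3}\big)\|\lambda\|^2 .
\end{equation}
Here $a,b\equiv1\pmod 3$ lie in $\Z[\zeta_3]$, and $|a|$ is the norm of $a$. Blomer, Goldmakher, and Louvel \cite{BGL14} extended it to every order $n\ge 3$. Recently de Faveri \cite{dF26} obtained the conjecturally optimal exponents for all $n$, and allowed $n$-th power free $a$ and $b$. The term $(AB)^{2/3}$ in \eqref{eq:HB} is necessary, as shown by Dunn and Radziwi\l\l{} \cite{DR24} under GRH and by de Faveri, Dunn, and Hoffstein \cite{DDH26} unconditionally.

These results order characters by the norm of $a$, which is not the conductor. The cubic character attached to $a=a_1a_2^2$ has conductor essentially $a_1a_2$. Of the $\asymp A\log A$ cubic characters with conductor norm at most $A$, only $O(A)$ have $|a|\le A$. Thus the known optimal inequalities see a subfamily of density zero. The full family is the one that corresponds to cyclic cubic extensions ordered by discriminant, and it also arises when sieving for squarefree moduli \cite[Remark 1.1.3]{DIPP26}. In this paper we prove that \eqref{eq:HB} holds for the full family.

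\subsection{Results}

Let $n\ge3$, and fix a number field $F$ containing the $n$-th roots of unity. Implied constants may depend on $n$ and $F$. Let $\cF_n(A)$ be the set of primitive Hecke characters $\chi$ of $F$ with $\chi^n=1$ and conductor of norm at most $A$. Put
\[
\Delta_n(A,B):=\sup_{\|\lambda\|=1}\sum_{\chi\in\cF_n(A)}\Big|\sum_{|b|\le B}\mu^2(b)\lambda_b\chi(b)\Big|^2,
\]
where $b$ runs over integral ideals and $\|\cdot\|$ is the $\ell^2$ norm. Define $\Delta_n^{\mathrm{all}}(A,B)$ in the same way, without the factor $\mu^2(b)$.

Opening the square and applying the generalized Lindel\"of hypothesis to each off-diagonal term gives $\Delta_n(A,B)\ll_\ve(AB)^\ve(A+A^{1/2}B)$. For $n=3$, de Faveri \cite[Proposition 8.1]{dF26} came close to this unconditionally, with
\begin{equation}\label{eq:previous}
\Delta_3(A,B)\ll_\ve(AB)^\ve\big(A+A^{1/2}B+(AB)^{2/3}\big).
\end{equation}
Since $(AB)^{2/3}\le A+A^{1/2}B$, the two bounds in fact agree. Our main theorem removes the term $A^{1/2}B$.

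\begin{theorem}[Cubic large sieve ordered by conductor]\label{thm:main}
For all $A,B\ge1$ and $\ve>0$,
\[
\Delta_3(A,B)\ll_\ve(AB)^\ve\big(A+B+(AB)^{2/3}\big).
\]
\end{theorem}

\begin{theorem}[Sequences with arbitrary support]\label{thm:all}
For all $A,B\ge1$ and $\ve>0$,
\[
\Delta^{\mathrm{all}}_3(A,B)\ll_\ve(AB)^\ve\big(AB^{1/3}+B+(AB)^{2/3}\big).
\]
\end{theorem}

For $F=\Q(\zeta_3)$, both theorems are optimal in every range, up to the factor $(AB)^\ve$. This follows from \cite[Theorem 1.1]{DDH26} and, for the term $AB^{1/3}$, from taking $\lambda$ to be the indicator function of the cubes.

\subsection{Some applications}

At $A=B$, Theorem \ref{thm:main} lowers the exponent $3/2$ of \eqref{eq:previous} to $4/3$. The same gain passes to the fourth moment.

\begin{corollary}[Cubic fourth moment]\label{cor:fourth}
For $X\ge1$ we have $\sum_{\chi\in\cF_3(X)}|L(\frac12,\chi)|^4\ll_\ve X^{4/3+\ve}$.
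\end{corollary}

De Faveri deduced from \eqref{eq:previous} the bound $X^{1+\ve}$ for the second moment over $\cF_3(X)$, and asked for analogues when $n\ge4$. Embedding $\cF_n(X)$ in the family of all ray class characters gives the exponent $5/4$. Applying a large sieve to the longest factor of the conductor, as in \cite[Section 9]{dF26}, gives nothing below $7/6$. We do not reach the expected exponent $1$, but we come within $1/12$ of it for all $n$.

\begin{theorem}[Second moment for every order]\label{thm:second}
For $n\ge4$ and $X\ge1$ we have $\Delta_n(X,X^{1/2})\ll_\ve X^{13/12+\ve}$, and
\[
\sum_{\chi\in\cF_n(X)}|L(\tfrac12,\chi)|^2\ll_\ve X^{13/12+\ve}.
\]
\end{theorem}

Part of the method also works over $\Q$.

\begin{theorem}[Cubic Dirichlet characters]\label{thm:dirichlet}
Let $\chi$ run over the primitive cubic Dirichlet characters of conductor at most $Q$. For all $Q,M\ge1$ and all complex $\lambda_m$,
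\[
\sum_\chi\Big|\sum_{m\le M}\lambda_m\chi(m)\Big|^2\ll_\ve(QM)^\ve\big(M+Q^{10/9}M^{1/3}\big)\|\lambda\|^2.
\]
\end{theorem}

This improves the large sieve of Baier and Young \cite[Theorem 1.4]{BY10} for $Q^{11/12}<M<Q^{5/3}$. At $M=Q$ it replaces $Q^{3/2}$ with $Q^{13/9}$. We do not expect it to be optimal.

\subsection{Discussion of the main ideas}

The characters in Theorem \ref{thm:main} are essentially $\chi_{a_1}\bchi_{a_2}$, with $a_1$ and $a_2$ coprime of norms $A_1\ge A_2$. So we need a large sieve for reduced fractions $a_1/a_2$. Young considered this cubic kernel in \cite[Section 6]{You21}, and proved a large sieve for fractions against all Dirichlet characters in \cite{You22}. Coprimality must be used, since the pairs $a_1=a_2$ would contribute $A^{1/2}B$. For this sketch take $A_1=A_2=N$ and $B=NR$, with $1\le R\le N$.

\subsubsection{Amplification by cubes}
De Faveri applies Poisson summation in $a_1$ and merges the dual variable with $a_2$. The diagonal terms of this process have size $A_1A_2+BA_2$, which does not grow as $A_1$ increases up to $B$. We use this room by replacing $a_1$ with $a_1p^3$, where $|p|^3\approx R$. Each character is then counted $R^{1/3}$ times, and we can hope for the bound $BNR^{-1/3}=(AB)^{2/3}$. Enlarging a family by perfect powers is a known device. It appears with squares in work of Li \cite{Li24} and with sixth powers in \cite{OAI26}, and is related to \cite[Lemma 9]{HB95}.

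\subsubsection{Small ratios}
The enlarged sum contains many fractions which reduce to an integral ideal $k$ with $|k|\le R$, and these cancel the entire gain. A second Poisson summation isolates them. We get an upper bound for our quadratic form $T^*T$ by $(AB)^{2/3}$ times the identity, plus a form of low rank built from the vectors $v_k=\bchi_k$. If $\nu$ is a unit eigenvector for the top eigenvalue $\Lambda$ of $T^*T$, then
\[
|\langle\nu,v\rangle|^2\le\Lambda^{-1}\|Tv\|^2\qquad\text{for all }v.
\]
It therefore suffices to bound $T$ on the span of the $v_k$. There the sum over $b$ is smooth, and coprimality ensures that its character is non-trivial.

\subsubsection{Closing the argument}
We apply the functional equation in $b$. The root number couples $k$ with $a_2$ but not with $a_1$, and a Hilbert--Schmidt estimate then gives enough saving in the sum over $k$. Sieving for squarefree $b$ leaves a tail, which we bound by the very norm we are estimating. If $\cE$ is the factor by which Theorem \ref{thm:main} fails, the outcome is $\cE\ll A^\ve\cE^{1/2}$.

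For $B\ge A$ we instead use duality and amplify $b$ by cubes. This part is much shorter, and also gives Theorem \ref{thm:all}.

\section{Background}

\subsection{Characters of order $n$}

We use the characters of Friedberg, Hoffstein, and Lieman \cite{FHL03}, as described in \cite[Section 2]{dF26}. Fix a suitable finite set $S$ of finite places, containing those above $n$. Let $I$ be the set of non-zero integral ideals coprime to $S$. From now on ideals lie in $I$ unless stated otherwise. There is a finite quotient $R_{\mathfrak c}$ of a ray class group, of exponent $n$. We call the image $[a]\in R_{\mathfrak c}$ the \emph{class} of $a$, and the characters of $R_{\mathfrak c}$ \emph{class characters}. These are exactly the Hecke characters of order dividing $n$ that are unramified outside $S$.

For a Hecke character $\xi$ with $\xi^n=1$, let $\f(\xi)\in I$ be the part of its conductor coprime to $S$. The \emph{type} of $\xi$ is the tuple of its local components at $S$. There are finitely many types. The symbol $\chi_a(b)$ has the following properties.
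\begin{enumerate}
\item It is completely multiplicative in $a$ and in $b$. It is an $n$-th root of unity if $(a,b)=1$, and zero otherwise.
\item (Reciprocity) We have $\chi_a(b)=\alpha([a],[b])\chi_b(a)$, where $|\alpha|=1$.
\item If $a$ is $n$-th power free, then $\chi_a$ agrees on $I$ with a primitive Hecke character, and $\f(\chi_a)$ is the radical of $a$. The type of $\chi_a$ depends only on $[a]$.
\end{enumerate}
The last assertion holds because $\chi_a$ is by construction the Kummer character of an element $xm_E$, where $m_E$ depends only on $[a]$ and $x$ is an $n$-th power at each place of $S$.

At a prime $p\in I$, every character of order dividing $n$ of the local units is a power of that of $\chi_p$. Hence each element of $\cF_n(A)$ agrees on $I$ with
\begin{equation}\label{eq:param}
\psi\,\chi_{a_1}\chi_{a_2}^2\cdots\chi_{a_{n-1}}^{n-1},
\end{equation}
where $\psi$ is a class character and $a_1\cdots a_{n-1}$ is squarefree of norm at most $A$.

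\subsection{Conventions}

The symbols $\sumstar$ and $\sumflat$ restrict a sum to squarefree and cube-free ideals, respectively. We write $a\sim A$ for $A\le|a|<2A$, and $b\asymp B$ for $B/2\le|b|\le4B$. In each argument there is a large parameter $X$, and all lengths are at most $X^{O(1)}$. We write $f\lesssim g$ for $f\ll_\ve X^{O(\ve)}g$. Under a summation sign, $|h|\lesssim H$ means $|h|\le X^{c\ve}H$ for a suitable constant $c$. Errors smaller than every fixed power of $X$ are omitted. We often use the divisor bound in the form $\sum_{d,b}|\lambda_{db}|^2\lesssim\|\lambda\|^2$.

Fix smooth functions $W$ and $w$ on $[0,\infty)$ with $1_{[0,1]}\le W\le1_{[0,2]}$ and $1_{[1,2]}\le w\le1_{[1/2,4]}$.

An integral ideal of norm $X^{O(1)}$ has $\lesssim1$ possible $S$-parts. By Cauchy--Schwarz we may therefore restrict to $b\in I$ when bounding $\Delta_n$ and $\Delta_n^{\rm all}$. The character $\psi$ in \eqref{eq:param} can be absorbed in $\lambda$. After splitting a variable into classes, reciprocity lets us interchange $\chi_a(b)$ and $\chi_b(a)$ in any large sieve inequality.

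\subsection{Known inequalities}

Let $n=3$. By \cite[Theorem 1.1]{dF26},
\begin{equation}\label{eq:LS1}
\sumflat_{|a|\le N}\Big|\sumflat_{|b|\le B}\lambda_b\chi_b(a)\Big|^2\lesssim\big(N+B+(NB)^{2/3}\big)\|\lambda\|^2.
\end{equation}
Writing $a=a_0e^3$ with $a_0$ cube-free and summing over $e$ gives
\begin{equation}\label{eq:LS2}
\sum_{|a|\le N}\Big|\sumflat_{|b|\le B}\lambda_b\chi_b(a)\Big|^2\lesssim\big(N+N^{1/3}B+(NB)^{2/3}\big)\|\lambda\|^2.
\end{equation}
For $A_1\ge A_2$, \cite[Proposition 8.1]{dF26} states that
\begin{equation}\label{eq:LS3}
\sum_{\substack{a_1\sim A_1\\ a_2\sim A_2}}\Big|\sumstar_{b\sim B}\lambda_b\chi_b(a_1a_2^2)\Big|^2\lesssim\big(A_1A_2+A_1^{1/3}A_2^{2/3}B+A_1^{2/3}A_2^{1/3}B^{2/3}\big)\|\lambda\|^2.
\end{equation}

\section{Functional equations and root numbers}

In this section $\xi$ and $\xi'$ are primitive of order dividing $n$, and $\epsilon(\xi)$ is the root number. Recall that $|\epsilon(\xi)|=1$ and $\epsilon(\overline\xi)=\overline{\epsilon(\xi)}$.

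\begin{lemma}[Root number of a product]\label{lem:root}
If $\f(\xi)$ and $\f(\xi')$ are coprime, then
\[
\epsilon(\xi\xi')=\eta\,\epsilon(\xi)\,\epsilon(\xi')\,\xi(\f(\xi'))\,\xi'(\f(\xi)),
\]
where $|\eta|=1$ and $\eta$ depends only on the types of $\xi$ and $\xi'$.
\end{lemma}

\begin{proof}
Factor the root numbers into local ones. The infinite places are complex and contribute $1$. At a finite $v\notin S$, one of the characters, say $\xi'$, is unramified. Then $\epsilon_v(\xi\xi')/(\epsilon_v(\xi)\epsilon_v(\xi'))=\xi'(p_v)^{\operatorname{ord}_v\f(\xi)}$ by the formula for unramified twists \cite[Section 3]{Tat79}. The places in $S$ give $\eta$.
\end{proof}

Call $V$ \emph{admissible} if $V=W$, or if $V(x)=w(x)^2x^z$ with $|\Re z|\le1$ and $|\Im z|\lesssim1$.

\begin{lemma}[Poisson summation]\label{lem:poisson}
Let $V$ be admissible, $\xi$ non-trivial, $C=|\f(\xi)|$, and $\sigma\in\{\ve,\frac12\}$. If $H\gg C/Y$, then
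\[
\sum_bV\Big(\frac{|b|}Y\Big)\xi(b)=\frac{\epsilon(\xi)}{2\pi i}\int_{(\sigma)}G(s)\,Y^{1-s}C^{s-1/2}\sum_{|h|\lesssim H}\frac{\overline\xi(h)}{|h|^s}\,ds.
\]
Here $G$ depends only on $V$ and the type of $\xi$. We have $G(s)\lesssim1$, and the integral may be truncated to $|\Im s|\lesssim1$.
\end{lemma}

\begin{proof}
With the Euler factors at $S$ removed, the functional equation reads $L^S(s,\xi)=\epsilon(\xi)C^{1/2-s}\gamma(s)L^S(1-s,\overline\xi)$, where
\[
\gamma(s)=C_0^{1/2-s}\Big(\frac{\Gamma(1-s)}{\Gamma(s)}\Big)^{[F:\Q]/2}\prod_{v\in S}\frac{L_v(1-s,\overline\xi)}{L_v(s,\xi)}
\]
and $C_0>0$ depend only on the type. The function $\gamma$ is holomorphic for $\Re s<1$. It vanishes at $0$, which is the only possible pole of the Mellin transform $\widehat V$. So $G(s):=\widehat V(1-s)\gamma(1-s)$ is holomorphic and rapidly decaying for $\Re s>0$. Mellin inversion and the functional equation give the formula on $\Re s=2$, with a complete sum over $h$. Now move the contour far to the right for large $h$, and to $\Re s=\sigma$ for the other terms.
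\end{proof}

We also record a standard consequence of the approximate functional equation \cite[Theorem 5.3]{IK04}. Let $\mathcal G\subset\cF_n(C)$, $|t|\lesssim1$, and $k\in\{1,2\}$. Then
\begin{equation}\label{eq:AFE}
\sum_{\xi\in\mathcal G}|L(\tfrac12+it,\xi)|^{2k}\lesssim\sup_{\|\lambda\|=1}\sum_{\xi\in\mathcal G}\Big|\sumstar_{|b|\lesssim C^{k/2}}\lambda_b\xi(b)\Big|^2 .
\end{equation}
To see this, apply it to $L^k$ and separate the conductor from the weight by Mellin inversion. Write the summation variable as an $S$-part times $bm^2$, with $b$ squarefree, and apply Minkowski's inequality to the $S$-part and to $m$.

\section{Preliminary lemmas}

The first lemma is the usual Poisson step of \cite{HB00,BGL14}. We need a version that keeps track of the coefficients.

\begin{lemma}[Poisson inequality]\label{lem:PI}
Let $1\le j<n$ and $N\ge1$, and put $\epsilon_b=\epsilon(\chi_b^j)$. Let $\lambda$ be supported on squarefree $b\asymp B$ in one class. Then
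\begin{multline*}
\sum_{|a|\le N}\Big|\sum_b\lambda_b\chi_b^j(a)\Big|^2\lesssim N\|\lambda\|^2\\
+\int\sum_{d,g}\sum_{r\mid d}\frac{N|d|}{B|r|}\sum_{|h|\lesssim\frac{B^2|r|}{N|d|^2}}\Big|\sum_b\lambda_{dgb}\,\epsilon_{gb}\Big(\frac{|dgb|}B\Big)^z\chi_b^j(r)\bchi_b^j(h)\Big|^2|dz|,
\end{multline*}
where the integral is over $\Re z=\ve-\frac12$, $|\Im z|\lesssim1$.
\end{lemma}

\begin{proof}
Insert $W(|a|/N)$, open the square, and write the two variables as $db$ and $db'$ with $(b,b')=1$. The terms $b=b'=1$ give $O(N\|\lambda\|^2)$. In the others, detect $(a,d)=1$ by M\"obius inversion with a variable $r\mid d$. Apply Lemma \ref{lem:poisson} to $\chi_b^j\bchi_{b'}^j$, with $Y=N/|r|$, $\sigma=\ve$, and $z=s-\frac12$. By Lemma \ref{lem:root} and reciprocity, the root number is $\epsilon_b\overline{\epsilon_{b'}}$ times a unimodular factor depending only on $d$.

Restoring the term $b=b'=1$ in the dual expression costs $\lesssim|\lambda_d|^2$. We may then detect $(b,b')=1$ by M\"obius inversion with a variable $g$. The sums over $b$ and $b'$ separate, and $2|xy|\le|x|^2+|y|^2$ finishes the proof.
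\end{proof}

The next lemma is de Faveri's merging argument, in a form valid for every order.

\begin{lemma}[Large sieve for ratios]\label{lem:ratio}
For $1\le j<n$ and $N,B\ge1$,
\[
\sum_{|a|,|a'|\le N}\Big|\sumstar_{|b|\le B}\lambda_b\chi_b^j(a)\bchi_b^j(a')\Big|^2\lesssim(N^2+NB)\|\lambda\|^2.
\]
\end{lemma}

\begin{proof}
We may assume that $b\sim B$ lies in one class. A trivial estimate shows that the right side of Lemma \ref{lem:PI} is $\lesssim(N+B^2)\|\lambda\|^2$. Now apply Lemma \ref{lem:PI} to the sum over $a$, for each $a'$. The resulting inner sum depends on $h$ and $a'$ only through $ha'$, which has norm $\lesssim B^2|r|/|d|^2$. Merge these variables and use the estimate just noted, with inner length $O(B/|d|)$. Each $(d,g,r)$ contributes $\lesssim NB\sum_b|\lambda_{dgb}|^2$.
\end{proof}

From here until Section \ref{sec:consequences} we take $n=3$.

\begin{lemma}[Off-diagonal mean square]\label{lem:gram}
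For $H,N\ge1$,
\[
\sumstar_{\substack{|h|,|h'|\le H\\h\ne h'}}\Big|\sum_aW\Big(\frac{|a|}N\Big)\chi_h(a)\bchi_{h'}(a)\Big|^2\lesssim NH^2.
\]
\end{lemma}

\begin{proof}
Write $h=dh_1$ and $h'=dh_2$ with $(h_1,h_2)=1$. By Mellin inversion, the summand is $\lesssim N\int_{|t|\lesssim1}|L(\frac12+it,\chi_{h_1}\bchi_{h_2})|^2\,dt$. By \eqref{eq:AFE} and Lemma \ref{lem:ratio}, the sum over $h_1,h_2$ is $\lesssim N(H/|d|)^2$. Sum over $d$.
\end{proof}

\begin{lemma}[Amplification by cubes]\label{lem:amp}
Let $P_\nu(a,y)=\sum_x\nu_x\kappa(x,y)\chi_x(a)$. Here $x$ runs over a set of ideals of norm $X^{O(1)}$, $y$ runs over a finite set, and $\kappa$ is arbitrary. Let $\mathcal A$ be a set of pairs $(a,y)$ with $|a|\le N$. Suppose that the unit vector $\nu$ maximizes $\sum_{\mathcal A}|P_\nu|^2$, and call the maximum $\Lambda$. Then for $N'\ge N$,
\[
\Lambda\lesssim\Big(\frac N{N'}\Big)^{1/3}\sum_{|a|\lesssim N'}\sum_y|P_\nu(a,y)|^2.
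\]
\end{lemma}

\begin{proof}
For a prime $p$, the difference $P_\nu(a,y)-P_\nu(ap^3,y)$ is the part of $P_\nu(a,y)$ with $p\mid x$. Hence
\[
\Lambda\le2\sum_{(a,y)\in\mathcal A}|P_\nu(ap^3,y)|^2+2\Lambda\sum_{p\mid x}|\nu_x|^2.
\]
Sum over the $\gg X^{\ve/2}(N'/N)^{1/3}$ primes with $|p|\le X^\ve(N'/N)^{1/3}$. The last term contributes $O(\Lambda\log X)$, which is absorbed in the left side. Each ideal has $O(\log X)$ representations as $ap^3$.
\end{proof}

\section{Long sums}\label{sec:long}

Let $A_1\ge A_2\ge1$, and from now on write $A=A_1A_2$. Let $\cX$ be the set of pairs $a_1\sim A_1$, $a_2\sim A_2$ in two fixed classes, with $a_1a_2$ squarefree. We identify a pair with the character $\chi=\chi_{a_1}\bchi_{a_2}$. By \eqref{eq:param}, dyadic decomposition, and complex conjugation, it suffices to prove Theorems \ref{thm:main} and \ref{thm:all} with $\cX$ in place of $\cF_3(A)$. Put
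\[
\Psi(B):=\sup_{\|\nu\|=1}\sum_{|b|\le B}\Big|\sum_{\chi\in\cX}\nu_\chi\chi(b)\Big|^2.
\]
We handle the root numbers below as in \cite[Section 5]{dF26}.

\begin{lemma}[Initial dual bound]\label{lem:dual}
We have $\Psi(B)\lesssim B+AA_2+AB^{1/3}+(A_1B)^{2/3}A_2^{1/3}$.
\end{lemma}

\begin{proof}
Insert $W(|b|/B)$ and open the square, with pairs $(a_1,a_2)$ and $(a_1',a_2')$. Equal pairs give $O(B)$. Fix $d_{ij}=(a_i,a_j')$ and write
\[
a_1=d_{11}d_{12}u_1,\quad a_2=d_{21}d_{22}u_2,\quad a_1'=d_{11}d_{21}v_1,\quad a_2'=d_{12}d_{22}v_2,
\]
so that $(u_1u_2,v_1v_2)=1$. Then $u_i\sim U_i$ and $v_i\sim V_i$, where $\frac12\le U_i,V_i\le A_i$ and $U_1U_2=V_1V_2=A/|d_{11}d_{12}d_{21}d_{22}|$. The sum over $b$ carries the condition $(b,d_{11}d_{22})=1$ and the character
\[
\bchi_{d_{12}}\chi_{d_{21}}\cdot\chi_{u_1}\bchi_{u_2}\cdot\bchi_{v_1}\chi_{v_2},
\]
which is non-trivial for distinct pairs. Remove the condition by M\"obius inversion with $r\mid d_{11}d_{22}$, and apply Lemma \ref{lem:poisson} with $\sigma=\ve$. We may take $H=|d_{12}d_{21}r|(U_1U_2)^2/B$, so that
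\begin{equation}\label{eq:Hrange}
(U_1U_2)^2/B\le H\le A^2/B.
\end{equation}
The factor in front of the dual sum is $\lesssim(B/H)^{1/2}$. Restoring the equal pairs in the dual expression costs $\lesssim A$ in total, since $(BH)^{1/2}\le A$.

By Lemma \ref{lem:root} and reciprocity, the root number is $\bchi_{u_1}(v_2)\chi_{v_1}(u_2)$ times a unimodular function of $(u_1,u_2)$ and one of $(v_1,v_2)$. These symbols enforce $(u_1,v_2)=(v_1,u_2)=1$. Detect $(u_1,v_1)=1$ by M\"obius inversion with $g$, and drop $(u_2,v_2)=1$ after taking absolute values. For each $g$ and each point of the contour, we are left with
\[
\Big(\frac BH\Big)^{1/2}\sum_{|h|\lesssim H}\sum_{u_2,v_2}\Big|\sum_{g\mid u_1}\nu'_{u_1,u_2}\bchi_{u_1}(hv_2)\Big|\,\Big|\sum_{g\mid v_1}\nu''_{v_1,v_2}\chi_{v_1}(hu_2)\Big|,
\]
where $\nu'$ and $\nu''$ are the corresponding entries of $\nu$ times bounded factors.

Apply Cauchy--Schwarz. In the first factor, merge $hv_2$ into one variable and use \eqref{eq:LS2} for each $u_2$. By \eqref{eq:Hrange},
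\[
\Big(\frac BH\Big)^{1/2}\Big(HV_2+(HV_2)^{1/3}U_1+(HV_2U_1)^{2/3}\Big)\ll AA_2+(A_1B)^{2/3}A_2^{1/3}+AB^{1/3}.
\]
The second factor is symmetric. The products of the coefficient norms sum to $\lesssim1$ over $d_{ij},r,g$, by Cauchy--Schwarz and the divisor bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
By duality we must bound $\Psi(B)$. Let $B'=AA_2$. If $B\ge B'$, Lemma \ref{lem:dual} suffices. Since $B'\le A^{3/2}$, that lemma also gives $\Psi(B')\lesssim AB'^{1/3}$. So for $B<B'$, Lemma \ref{lem:amp} with $x=a_1a_2^2$ gives $\Psi(B)\lesssim(B/B')^{1/3}AB'^{1/3}=AB^{1/3}$.
\end{proof}

If $B\ge A$ then $AB^{1/3}\le(AB)^{2/3}$, so Theorem \ref{thm:main} follows in this range.

\section{Isolation of small ratios}

We turn to $B\le A$. We take $X=A$, which we may assume is large. Put
\[
\Phi(B):=\sup_{\|\lambda\|=1}\sum_{\chi\in\cX}\Big|\sumstar_{|b|\le B}\lambda_b\chi(b)\Big|^2,\qquad \cE:=1+\sup_{1\le B\le A}\frac{\Phi(B)}{A+(AB)^{2/3}}.
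\]
Our goal is $\cE\lesssim1$. Fix a class $\cC$. For $\nu$ supported on squarefree $b\asymp B$ with $[b]=\cC$, define
\[
(T\nu)(\chi):=\sum_b\nu_b\,w(|b|/B)\,\chi(b)\qquad(\chi\in\cX).
\]
Let $\Lambda$ be the largest eigenvalue of $T^*T$, let $\nu$ be a corresponding unit eigenvector, and put $\lambda_b=\nu_bw(|b|/B)$. In this section and the next we assume that $A_1<B\le A$, so that
\begin{equation}\label{eq:R}
R:=B/A_1\quad\text{satisfies}\quad1<R\le A_2\le A_1.
\end{equation}

\begin{prop}[Majorant of low rank]\label{prop:majorant}
There is $z$ with $|\Re z|\le1$ and $|\Im z|\lesssim1$ such that
\[
\Lambda\lesssim(AB)^{2/3}+\sumstar_D\sum_{\rho\mid D^2}\ \sumflat_{|k||D|^2\le R}\Big(\frac{A_1A_2^2|D|}{|k|}\Big)^{1/3}|\ell(D,\rho,k)|^2,
\]
where $\ell(D,\rho,k):=\sum_b\lambda_{Db}(|Db|/B)^z\chi_{\rho k}(b)$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:amp} and reciprocity, $\Lambda\lesssim R^{-1/3}\Sigma$, where
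\[
\Sigma:=\sum_{|a|\lesssim B}\sum_{a_2\sim A_2}\Big|\sum_b\lambda_b\chi_b(a)\bchi_b(a_2)\Big|^2.
\]
Apply Lemma \ref{lem:PI} with $j=1$ to the sum over $a$, and merge $u=ha_2$. This gives
\[
\Sigma\lesssim BA_2+\int\sum_{d_1,g_1}\sum_{r_1\mid d_1}\frac{|d_1|}{|r_1|}\sum_{|u|\lesssim U}\Big|\sum_b\lambda'_b\bchi_b(u)\Big|^2|dz_1|,\qquad U=\frac{BA_2|r_1|}{|d_1|^2}.
\]
Here $\lambda'_b=\lambda_{d_1g_1b}\,\epsilon(\chi_{g_1b})(|d_1g_1b|/B)^{z_1}\chi_b(r_1)$ is supported on $b\asymp B_1:=B/|d_1g_1|$.

Whenever the sum over $u$ is non-empty, apply Lemma \ref{lem:PI} to it with $j=2$. Call the new variables $d_2,g_2,r_2,z_2$, and the dual variable $k'$. The diagonal terms again total $\lesssim BA_2$. Put $D=d_1g_1d_2g_2$ and $\beta=|g_1d_2|/|r_2|$, so that $1\le\beta\le|D|$. The other terms have weight and dual length
\[
\frac{|d_1|}{|r_1|}\cdot\frac{U|d_2|}{B_1|r_2|}=A_2\beta\qquad\text{and}\qquad\frac{B_1^2|r_2|}{U|d_2|^2}=\frac B{A_2\beta^2|r_1r_2|}\le\frac B{A_2\beta^2}.
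\]
Their inner sums contain the factor $\epsilon(\chi_{g_1d_2g_2b})\overline{\epsilon(\chi_{g_2b})}$. By Lemma \ref{lem:root} and reciprocity, this is $\chi_b(g_1d_2)^2$ times a unimodular constant independent of $b$. As $(b,D)=1$, the whole twist $\chi_b(r_1r_2^2g_1^2d_2^2)$ equals $\chi_b(\rho)$ for some $\rho\mid D^2$. Thus the inner sum has absolute value $|\ell(D,\rho,k')|$, with $z=z_1+z_2$.

Write $k'=ke^3$ with $k$ cube-free. Removing the condition $(b,e)=1$ by M\"obius inversion gives $|\ell(D,\rho,ke^3)|^2\lesssim\sum_{f\mid e}|\ell(Df,\rho,k)|^2$. For each $k$ there are $\lesssim(B/A_2\beta^2|k|)^{1/3}$ values of $e$. Rename $Df$ as $D$, and note that each $(D,\rho)$ comes from $\lesssim1$ choices of $d_i,g_i,r_i,f$. Taking the worst $z$, we obtain
\[
\Lambda\lesssim R^{-1/3}BA_2+\sumstar_D\sum_{\rho\mid D^2}\ \sumflat_{|k|\lesssim B/A_2}\Big(\frac{A_1A_2^2|D|}{|k|}\Big)^{1/3}|\ell(D,\rho,k)|^2.
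\]
The first term is $A_1^{1/3}A_2B^{2/3}\le(AB)^{2/3}$.

It remains to remove the ranges $k\sim K$ with $K|D|^2\gg R$. By \eqref{eq:LS1}, such a range contributes $\lesssim\sum_b|\lambda_{Db}|^2$ times
\[
\Big(\frac{A_1A_2^2|D|}K\Big)^{1/3}\Big(K+\frac B{|D|}+\Big(\frac{KB}{|D|}\Big)^{2/3}\Big)\lesssim(A_1|D|B^2)^{1/3}+(AB)^{2/3}+A^{1/3}B.
\]
This is $O((AB)^{2/3})$, because $|D|\le4B$ and $B\le A$.
\end{proof}

\section{Removal of small ratios}

We now bound $T$ on the vectors that represent the functionals $\ell$. The saving comes from the following estimate, in which treating $k$ trivially would cost at least $K$ instead of $K^{2/3}$.

\begin{lemma}[Hilbert--Schmidt estimate]\label{lem:HS}
Let $1\le H,K\lesssim A_2\le A_1$, $|\eta_h|\le1$, and $\|c\|=1$. Then
\[
\sum_{|a_1|\le A_1}\sum_{|a_2|\le A_2}\Big|\sumstar_{|h|\le H}\ \sumstar_{|k|\le K}\eta_hc_k\,\chi_k(a_2)\chi_{a_2k}(h)\bchi_{a_1}(h)\Big|^2\lesssim A_1A_2HK^{2/3}.
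\]
\end{lemma}

\begin{proof}
Restrict $h$ to one class. Consider the column vectors $e_a=(\chi_a(h))_h$ and the matrices $M_N=\sum_aW(|a|/N)e_ae_a^*$. The diagonal entries of $M_N$ are $O(N)$. By reciprocity and Lemma \ref{lem:gram}, its off-diagonal part has Hilbert--Schmidt norm $\lesssim HN^{1/2}$. So every positive semidefinite matrix $P$ satisfies
\begin{equation}\label{eq:trace}
\tr(PM_N)\lesssim N\tr P+HN^{1/2}\|P\|_{\rm HS}.
\end{equation}
Let $\eta$ be the diagonal matrix with entries $\eta_h$, and put
\[
x_{a_2}=\eta\sum_kc_k\chi_k(a_2)e_{a_2k},\qquad P=\sum_{|a_2|\le A_2}x_{a_2}x_{a_2}^*.
\]
The sum in the lemma is at most $\tr(PM_{A_1})$. Applying \eqref{eq:LS2} to the sum over $a_2$, for each $h$, gives
\[
\tr P\lesssim H\big(A_2+A_2^{1/3}K+(A_2K)^{2/3}\big)\lesssim HA_2K^{1/3}.
\]
By Cauchy--Schwarz in $k$ and the divisor bound for $a_2k$, we have $P\lesssim\eta M_{A_2K}\eta^*$ as quadratic forms. Hence $\|P\|_{\rm HS}^2\lesssim\tr(\eta^*P\eta M_{A_2K})$, and \eqref{eq:trace} yields
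\[
\|P\|_{\rm HS}^2\lesssim HA_2^2K^{4/3}+H(A_2K)^{1/2}\|P\|_{\rm HS}.
\]
Since $H\lesssim A_2$, it follows that $\|P\|_{\rm HS}\lesssim H^{1/2}A_2K^{2/3}$. Now use \eqref{eq:trace} with $N=A_1$, and recall that $H\lesssim A_1$.
\end{proof}

\begin{lemma}[Smooth sums]\label{lem:smooth}
Let $V$ be admissible, $\psi$ a class character, and $q$ an ideal with radical $q_0$. Suppose that $1\le K\le A_2$, $2K|q_0|<A$, and $Y\gg A_1K|q_0|$. Then
\[
\sum_{\chi\in\cX}\Big|\sumstar_{k\sim K}c_k\sum_bV\Big(\frac{|b|}Y\Big)\psi(b)\chi_q(b)\chi(b)\bchi_k(b)\Big|^2\lesssim AYK^{2/3}\|c\|^2.
\]
\end{lemma}

\begin{proof}
For each $\chi=\chi_{a_1}\bchi_{a_2}$, split the sum over $k$ according to the $\lesssim1$ values of $g=(k,a_1a_2q_0)$. By Cauchy--Schwarz it suffices to treat a fixed $g$, with $\sum_{g\mid k}|c_k|^2$ in place of $\|c\|^2$. Let $q_1$ be the least common multiple of $g$ and $q_0$. Fix also $(a_1,q_1)$, $(a_2,q_1)$, and the class of $k$, for which there are $\lesssim1$ choices.

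Write $a_i=(a_i,q_1)a_i'$ and $k=gk'$. The condition on $k'$ is $(k',q_1a_1'a_2')=1$. The sum over $b$ now carries a condition $(b,q_2)=1$ and the character
\[
\xi\chi_{a_1'}\bchi_{a_2'}\cdot\bchi_{k'},
\]
where $\xi$ is fixed and $\f(\xi)q_2=q_1$. This character is non-trivial, because $|a_1'a_2'|\ge A/|q_1|>1$.

Remove the condition by M\"obius inversion with $f\mid q_2$, and apply Lemma \ref{lem:poisson} with $\sigma=\frac12$. The dual length is at most $|q_1a_1'a_2'k'|/Y\ll AK|q_0|/Y\ll A_2$. By Lemma \ref{lem:root}, the only factor of the root number involving both $k'$ and the $a_i'$ is
\[
\chi_{a_1'}(k')\,\bchi_{a_2'}(k')\,\bchi_{k'}(a_1'a_2').
\]
By reciprocity this is a constant times $\chi_{k'}(a_2')$. Thus, for each $f$ and each point $\frac12+it$ of the contour, we must bound
\[
Y\sum_{a_1',a_2'}\Big|\sum_{(k',a_1')=1}c'_{k'}\chi_{k'}(a_2')\sum_{|h|\lesssim A_2}\frac{\overline\xi(h)\,\chi_{a_2'k'}(h)\,\bchi_{a_1'}(h)}{|h|^{1/2+it}}\Big|^2,
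\]
where $|c'_{k'}|\le|c_{gk'}|$ and $c'$ does not depend on the $a_i'$.

Remove $(k',a_1')=1$ by M\"obius inversion and Cauchy--Schwarz, at the cost of a divisor function. Write $h=h_0m^2$ with $h_0$ squarefree, and apply Minkowski's inequality to $m$ and to dyadic ranges $h_0\sim H$. Each piece has weight $|m|^{-1}H^{-1/2}$, and is covered by Lemma \ref{lem:HS} with $2A_1,2A_2,2K$ in place of $A_1,A_2,K$. This gives the stated bound.
\end{proof}

Write $k=k_1k_2^2$ with $k_1k_2$ squarefree. Split the triples $(D,\rho,k)$ of Proposition \ref{prop:majorant} into $\lesssim1$ blocks $D\sim D_0$, $k_1\sim K_1$, $k_2\sim K_2$, with $D_0,K_1,K_2\ge1$. With $K:=K_1K_2^2$, each block satisfies
\begin{equation}\label{eq:block}
KD_0^2\le R.
\end{equation}
For a unit vector $c$ supported on a block, and $\chi\in\cX$, define
\[
Z_c(\chi):=\sum_{D,\rho,k}c_{D,\rho,k}\,\chi(D)\sum_b\mu^2(b)\,\omega_D(b)\,\chi(b)\,\bchi_{\rho k}(b).
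\]
Here $\omega_D(b)=V(|Db|/B)1_{(b,D)=1}1_{[Db]=\cC}$ and $V(x)=w(x)^2x^{\overline z}$.

\begin{prop}[Bound on the space of low rank]\label{prop:lowrank}
We have
\[
\sum_{\chi\in\cX}|Z_c(\chi)|^2\lesssim\cE\,\frac{AB}{D_0}\,\Omega,\qquad\text{where}\quad\Omega:=\Big(\frac{BKD_0^2}{A_2}\Big)^{1/3}.
\]
\end{prop}

\begin{proof}
By \eqref{eq:R} and \eqref{eq:block} we have $B/A_2\ge R\ge KD_0^2$, so
\begin{equation}\label{eq:Omega}
\Omega\ge(KD_0^2)^{2/3}.
\end{equation}
Define $E\ge1$ by $E^2=R/(K_1K_2D_0^2)$. For $b=b_0m^2$ with $b_0$ squarefree,
\[
\mu^2(b)=\sum_{\substack{e^2\mid b\\|e|\le E}}\mu(e)+\theta(m),\qquad\theta(m):=\sum_{\substack{e\mid m\\|e|>E}}\mu(e).
\]
Split $Z_c=Z'+Z''$ accordingly.

\emph{The sum $Z'$.} Fix $e,D,\rho,k_2$, replace $b$ with $e^2b$, and detect the class of $b$ with class characters. The factor $\bchi_{k_1}(e^2)$ goes into the coefficients. We apply Lemma \ref{lem:smooth} to the sum over $k_1$, with $q=\rho^2k_2D^3$ and $Y=B/|De^2|$. Its hypotheses hold, since $|q_0|\le4K_2D_0$, since $2K_1|q_0|\le8R\le8A^{1/2}<A$, and since $Y\ge A_1K_1K_2D_0/2$. Minkowski's inequality in $e$ and Cauchy--Schwarz in $D,\rho,k_2$ now give
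\[
\|Z'\|^2\lesssim D_0K_2\cdot\frac{AB}{D_0}K_1^{2/3}.
\]
This suffices, because $D_0K_2K_1^{2/3}\le\Omega$ by \eqref{eq:Omega}.

\emph{The sum $Z''$.} Here $|m|>E\ge1$. Consider a dyadic range $m\sim M$, so that $M>E/2$. Put $L=4B/(D_0M^2)$. Then $|b_0|\le L$, and we may assume $L\ge1$. For fixed $m$, we have a linear form in the values $\chi(Db_0)$, where $Db_0$ is squarefree of norm at most $4B/|m|^2\le\min(B,LD_0)$. By Cauchy--Schwarz in $m$, the definition of $\cE$, and the divisor bound, this range has squared norm
\[
\lesssim\cE\big(A+(ALD_0)^{2/3}\big)\,M\sum_{D,\rho}\sum_{m\sim M}\sum_{|b_0|\le L}\Big|\sum_kc_{D,\rho,k}\bchi_k(b_0m^2)\Big|^2.
\]
Apply \eqref{eq:LS2} to the longer of the sums over $m$ and $b_0$. With $N=\max(L,M)$, we get
\begin{equation}\label{eq:tail}
\lesssim\cE\,\frac{AB}{D_0}\Big(1+\frac{(LD_0)^{2/3}}{A^{1/3}}\Big)\Big(1+\frac K{N^{2/3}}+\frac{K^{2/3}}{N^{1/3}}\Big).
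\end{equation}
Since $N^3\ge LM^2\ge B/D_0\ge R^2/D_0\ge K^2$, the last bracket is $O(K^{2/3})$. Using also $N\ge L$, the product of the two brackets is
\[
\ll K^{2/3}+\frac{(LD_0)^{2/3}}{A^{1/3}}+(KD_0)^{2/3}\Big(\Big(\frac KA\Big)^{1/3}+\Big(\frac LA\Big)^{1/3}\Big).
\]
As $K,L\ll A$, the first and last terms are $O(\Omega)$ by \eqref{eq:Omega}. For the middle term, multiply the bounds $LD_0\ll B$ and $LD_0\ll B/E^2\le A_1KD_0^2$. This gives $(LD_0)^2/A\ll\Omega^3$, so \eqref{eq:tail} is acceptable.
\end{proof}

\section{The recursive argument}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Section \ref{sec:long}, it remains to show that $\cE\lesssim1$. We claim that for every $1\le B\le A$ and every class $\cC$,
\begin{equation}\label{eq:claim}
\Lambda\lesssim A+\cE^{1/2}(AB)^{2/3}.
\end{equation}
For $B\le A_1$ this follows from \eqref{eq:LS3}. So suppose that $B>A_1$ and $\Lambda>0$.

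Fix a block and a unit vector $c$ on it. By the definitions of $\ell$ and $Z_c$, we have $\sum\overline{c_{D,\rho,k}}\,\ell(D,\rho,k)=\langle\nu,v\rangle$ for a vector $v$ with $Tv=Z_c$. Since $T^*T\nu=\Lambda\nu$,
\[
|\langle\nu,v\rangle|^2=\Lambda^{-2}|\langle T\nu,Z_c\rangle|^2\le\Lambda^{-1}\|Z_c\|^2.
\]
Take the supremum over $c$ and apply Proposition \ref{prop:lowrank}. The contribution of the block to Proposition \ref{prop:majorant} is then
\[
\lesssim\Big(\frac{A_1A_2^2D_0}K\Big)^{1/3}\frac{\cE AB\,\Omega}{D_0\Lambda}=\frac{\cE(AB)^{4/3}}\Lambda.
\]
Hence $\Lambda\lesssim(AB)^{2/3}+\cE(AB)^{4/3}/\Lambda$, which proves \eqref{eq:claim}.

Splitting $b$ into classes and dyadic ranges, we deduce that $\Phi(B)\lesssim\cE^{1/2}(A+(AB)^{2/3})$ for all $1\le B\le A$. Thus $\cE\lesssim\cE^{1/2}$. As $\cE$ is finite, $\cE\lesssim1$.
\end{proof}

\section{Consequences for moments and Dirichlet characters}\label{sec:consequences}

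Corollary \ref{cor:fourth} follows at once from Theorem \ref{thm:main} and \eqref{eq:AFE}. For Theorem \ref{thm:second} we return to general $n$. We separate the factors of \eqref{eq:param} by H\"older's inequality. We then take even powers and use positivity, much as in Heath-Brown's treatment of double zeta sums \cite{HB79}.

\begin{lemma}[Several short variables]\label{lem:holder}
Fix $r\ge2$ and $1\le j_1,\dots,j_r<n$. Suppose that $1\le A_i\lesssim X^{1/2}$, $A_1\cdots A_r\lesssim X$, and $B\ll X^{1/2}$. Then for $\|\lambda\|=1$,
\[
\sum_{|a_1|\le A_1,\dots,|a_r|\le A_r}\Big|\sumstar_{|b|\le B}\lambda_b\prod_i\chi_b^{j_i}(a_i)\Big|^2\lesssim(A_1\cdots A_r)^{1/2}X^{7/12}.
\]
\end{lemma}

\begin{proof}
After replacing $X$ with $X^{1+O(\ve)}$, we can choose $\theta_i\in[\ve,\frac12]$ with $\sum\theta_i=1$ and $A_i\le X^{\theta_i}$. Put
\[
J_i(p)=\sumstar_{b,b'}|\lambda_b\lambda_{b'}|\,\Big|A_i^{-1/2}\sum_{|a|\le A_i}\chi_b^{j_i}(a)\bchi_{b'}^{j_i}(a)\Big|^p.
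\]
Opening the square and using H\"older's inequality bounds our sum by $\prod_iA_i^{1/2}J_i(1/\theta_i)^{\theta_i}$.

For an integer $k\ge1$, let $\tau(a)$ count the factorizations of $a$ into $k$ ideals of norm at most $A_i$. By Lemma \ref{lem:ratio},
\[
J_i(2k)=A_i^{-k}\sum_{a,a'}\tau(a)\tau(a')\Big|\sumstar_b|\lambda_b|\chi_b^{j_i}(a)\bchi_b^{j_i}(a')\Big|^2\lesssim A_i^k+X^{1/2}.
\]
Write $1/(2\theta_i)=k+t$ with $k$ an integer and $0\le t<1$. Then
\[
J_i(1/\theta_i)\le J_i(2k)^{1-t}J_i(2k+2)^t\lesssim X^{1/2+\theta_it(1-t)}.
\]
It remains to show that $\sum_i\phi(\theta_i)\le\frac1{12}$, where $\phi(\theta)=\theta^2t(1-t)$.

If $\theta\le\frac14$, then $\phi(\theta)\le\theta/16$. If $\frac14<\theta\le\frac12$, then
\[
\phi(\theta)-\tfrac{\theta}{16}=\tfrac{17}{2048}-2\big(\theta-\tfrac{23}{64}\big)^2.
\]
At most three $\theta_i$ exceed $\frac14$. If at most two do, these differences total at most $\frac{34}{2048}<\frac1{48}$. If three do, their mean is at most $\frac13<\frac{23}{64}$, so by concavity the total is at most $3(\frac1{36}-\frac1{48})=\frac1{48}$. Finally, $\frac1{16}+\frac1{48}=\frac1{12}$.
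\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:second}]
By \eqref{eq:AFE}, it suffices to bound $\Delta_n(X,X^{1/2})$. Use \eqref{eq:param}, and restrict $b$ to one class and one dyadic range $b\sim B$. By dyadic decomposition and positivity, we may sum over all $|a_j|\le A_j$, where $A_1\cdots A_{n-1}\ll X$. If every $A_j\le X^{1/2}$, Lemma \ref{lem:holder} gives the result.

If some $A_j>X^{1/2}$, apply Lemma \ref{lem:PI} to that variable. This replaces $a_j$ with a variable of exponent $n-j$ and length $\lesssim H:=B^2|r|/(A_j|d|^2)\le X^{1/2}$. The other lengths have product $O(X^{1/2})$, so Lemma \ref{lem:holder} now applies. Since
\[
\frac{A_j|d|}{B|r|}H^{1/2}\le A_j^{1/2},
\]
the dual terms total $\lesssim X^{13/12}$. The diagonal terms are $\lesssim X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dirichlet}]
Up to a character modulo $9$, our characters are $\psi_a=(\frac\cdot a)_3$. Here $a\equiv1\pmod3$ is a squarefree element of $\Z[\zeta_3]$ with no rational prime factor, and the conductor is the norm $|a|$; see \cite[Lemma 2.1]{BY10}. We may assume $a\sim Q$. We first prove that
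\begin{equation}\label{eq:BY}
\sum_{m\le M}\Big|\sum_{a\sim Q}\nu_a\psi_a(m)\Big|^2\lesssim(M+Q^{5/3})\|\nu\|^2.
\end{equation}
This is the first of the bounds in \cite[Theorem 1.4]{BY10}, but we need it without the restriction to squarefree $m$.

Proceed as in Lemma \ref{lem:dual}. Write the two variables as $a=dd'u$ and $a'=d\overline{d'}v$, where $|u|$ and $|v|$ are coprime. The terms $a=a'$ give $O(M\|\nu\|^2)$. In the others, remove $(m,|d|)=1$ by M\"obius inversion with a positive divisor $r$ of $|d|$. Then apply Poisson summation over $\Z$ to the primitive character $\psi_{d'}^2\psi_u\overline{\psi_v}$. The dual length is $H\asymp r|d'uv|/M\ll Q^2/M$, and the factor in front is $\lesssim(M/H)^{1/2}$.

By cubic reciprocity, the only factor of the Gauss sum involving both $u$ and $v$ is
\[
\psi_u(|v|)\overline{\psi_v(|u|)}=\Big(\frac{\overline v}u\Big)_3^2.
\]
It enforces $(u,\overline v)=1$, and we detect $(u,v)=1$ by M\"obius inversion. For each dual frequency, \eqref{eq:HB} bounds the resulting bilinear form by $\lesssim Q^{2/3}$ times the norms of its two coefficient sequences. Since $(M/H)^{1/2}H\ll Q$, this proves \eqref{eq:BY}.

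For $M\ge Q^{5/3}$ the theorem follows by duality. For smaller $M$, the proof of Lemma \ref{lem:amp} applies with rational primes, and gives the bound $(M/Q^{5/3})^{1/3}Q^{5/3}=Q^{10/9}M^{1/3}$.
\end{proof}

\end{document}
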